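\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{problem}[definition]{Problem}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\cR{\mathcal{R}}
\def\cE{\mathcal{E}}
\def\fm{\mathfrak{m}}
\def\bx{\mathbf{x}}
\def\eps{\varepsilon}
\def\Err{\mathrm{Err}}
\def\RE{\operatorname{Re}}
\newcommand{\br}[1]{\langle #1\rangle}

\title[The classical CLT with zero entropy on the two-torus]
{Zero entropy diffeomorphisms of the two-torus satisfying the classical central limit theorem}
\author{Claude}
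\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth conservative diffeomorphism of $\T^2$ with zero topological entropy that satisfies the classical central limit theorem. Dimension two is the least possible. We also obtain a smooth flow on $\T^3$, an analytic diffeomorphism of $\T^3$ and an analytic flow on $\T^4$ with the same properties. The lowest dimension known before, in all four cases, was five.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed orientable manifold and let $\zeta$ be a volume on $X$, that is, a probability measure with a positive smooth density.

\begin{definition}
A diffeomorphism $F$ preserving $\zeta$ satisfies the {\em classical central limit theorem (CLT)} if, for every real $A\in C^\infty(X)$ with $\zeta(A)=0$,
$$\frac1{\sqrt N}\sum_{0\le j<N}A\circ F^j\ \Longrightarrow\ \mathcal N(0,\sigma^2(A)),$$
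and $\sigma^2(A)>0$ for at least one such $A$. It satisfies the {\em weak invariance principle (WIP)} if the polygonal paths through the points $(i/N,\,N^{-1/2}\sum_{j<i}A\circ F^j)$ converge in law in $C[0,1]$ to a Brownian motion of variance $\sigma^2(A)$. For flows, sums are replaced by integrals.
\end{definition}

Thouvenot asked whether a smooth system with the CLT must have positive entropy (see \cite{CS}). For each finite $r$, Dolgopyat, Dong, Kanigowski and N\'andori \cite{DDKN} found a $C^r$ counterexample, whose dimension grows with $r$. Dolgopyat, Fayad and Kanigowski \cite{DFK} found an analytic flow with zero metric entropy and the classical CLT. It has positive topological entropy and its dimension is in the thousands. Colbrook and Stepaniants \cite{CS} recently constructed an analytic flow on a five-dimensional manifold such that both the flow and its time-one map have zero topological entropy and satisfy the classical CLT and the WIP.

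In these examples the Gaussian law is produced by mixing in the fiber of a skew product, and there is no room for such a fiber in a surface. We show that the answer to Thouvenot's question is negative already for surfaces.

\begin{Main}\label{thm:A}
For every $d\ge2$ there is a volume preserving $C^\infty$ diffeomorphism of $\T^d$ that has zero topological entropy and satisfies the classical CLT and the WIP. There is also a $C^\infty$ flow without rest points on $\T^{d+1}$ with these properties.
\end{Main}

\begin{Main}\label{thm:B}
For $d\ge3$ the diffeomorphism, the flow and the invariant volumes in Theorem \ref{thm:A} can be taken real analytic.
\end{Main}

The dimensions in Theorem \ref{thm:A} cannot be lowered. Indeed, the CLT implies ergodicity. An ergodic conservative circle diffeomorphism is smoothly conjugate to an irrational rotation. An ergodic conservative surface flow without rest points is a special flow over an irrational rotation under a smooth roof. In both cases the Denjoy--Koksma inequality bounds the ergodic sums along a sequence of times tending to infinity, so $\sigma^2\equiv0$. The following cases are not decided here.

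\begin{problem}
Is there an analytic surface diffeomorphism, or an analytic flow in dimension three, with zero entropy and the classical CLT? Can a smooth surface flow with rest points satisfy the classical CLT?
\end{problem}

We now describe the examples. Put
$$\alpha=\frac{\sqrt5-1}2,\qquad W(y)=\frac{\sin2\pi y}{2\pi}-\alpha y .$$
Let $\beta:\R\to\R$ be given by $\beta(0)=0$ and one of the formulas
$$\beta'(x)=c_0\exp\big(-|\sin\pi x|^{-1/10}\big)\ \ \text{(smooth case)},\qquad
\beta'(x)=1-\cos2\pi x\ \ \text{(analytic case)},$$
where $c_0$ makes $\beta(1)=1$.

\begin{definition}\label{def:flow}
For $a\in\R^{d-2}$ consider the divergence free vector field
$$V=-W'(y)\,\partial_x+\beta'(x)\,(\partial_y+a\cdot\partial_z),\qquad (x,y,z)\in\T\times\T\times\T^{d-2}.$$
Given a positive smooth function $\rho$ on $\T^d$, let $(K_t)$ be the flow of $V/\rho$. It preserves the volume $\mu$ with density proportional to $\rho$. Let $F_t(\bx,\theta)=(K_t\bx,\theta+t)$, a flow on $\T^d\times\T$.
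\end{definition}

For $d=2$ this is a torus flow with two degenerate saddles, of the kind introduced by Kochergin \cite{Ko}, except that in the smooth case the saddles have infinite order. Theorems \ref{thm:A} and \ref{thm:B} are contained in the next statement.

\begin{Main}\label{thm:C}
Let $d\ge2$ in the smooth case and $d\ge3$ in the analytic case. There are $a\in\R^{d-2}$ and a positive function $\rho$, smooth or analytic respectively, such that $K_1$ and $(F_t)$ have zero topological entropy and satisfy the classical CLT and the WIP.
\end{Main}

Expand an observable for $(F_t)$ in Fourier series in $\theta$. The zero mode has ergodic integrals of size $o(\sqrt T)$. The other modes give twisted integrals $\int A(K_t\bx)e^{2\pi ikt}dt$. We choose $\rho$ at random and show that the phases accumulated on different parts of an orbit are nearly independent. This requires infinitely many cocycles with polynomially large and independent ergodic integrals. In the smooth case a single flat saddle supplies them. In the analytic case they come from a circle of cusps.

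Two ideas are taken from \cite{DFK}: to make the base negligible by keeping the singularities of the roof weaker than $|u|^{-1/2}$, and to attach several cocycles to the singularities so that one of them is always large. The moment computations are related to superorthogonality \cite{Pi} and to Rio's inequality \cite{Rio}. The frequency $a$ is found by the method of Peres and Schlag \cite{PS}, in the counting form of Badziahin and Velani \cite{BV}.

Section \ref{sec:crit} states a criterion for the CLT and reduces Theorem \ref{thm:C} to it. The criterion is verified in the smooth case in Section \ref{sec:smooth}, proved in Section \ref{sec:tech}, and verified in the analytic case in Section \ref{sec:an}. The appendices treat the variance and the choice of $a$.

\section{CLT for random time changes}\label{sec:crit}

We write $e(t)=e^{2\pi it}$, $\|t\|=\mathrm{dist}(t,\Z)$ and $\br k=2+|k|$. The notation $A\lesssim B$ means $A\le CB$, where $C$ may depend on fixed parameters such as the order of a moment.

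We use three standard properties of the golden mean. First, $\|k\alpha\|\ge1/(3|k|)$ for $k\ne0$. Second, $M$ consecutive points of an orbit of the rotation by $\alpha$ are $O(1/M)$-dense. Third, the sum of a function $h$ over these points is $M\int h+O(\mathrm{Var}(h)\log\br M)$.

\begin{lemma}\label{lem:freq}
There are $a=(a_1,\dots,a_{d-2})$ and $C$ such that
\begin{equation}\label{eq:dio}
\|k\alpha+m\cdot a\|\gtrsim\br k^{-1}(\log\br k)^{-2}\br m^{-C}\qquad\text{for all }(k,m)\in\Z^{d-1}\setminus\{0\}.
\end{equation}
Moreover, if $d\ge3$, then for all large $R$
\begin{equation}\label{eq:dio2}
\|k\alpha+ma_1\|\gtrsim\frac1{R\,|m|\,(\log\log R)^3}\qquad\text{for }|k|\le R,\quad 1\le|m|\le(\log R)^2 .
\end{equation}
\end{lemma}

The proof is in Appendix \ref{app:freq}. We fix this $a$. It is absent when $d=2$, and \eqref{eq:dio2} is needed only in Section \ref{sec:an}.

\subsection{The special flow}
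Let $\lambda=\beta^{-1}$, let $Y=\T\times\T^{d-2}$, and let $\cR(u,v)=(u+\alpha,v+a)$. All nonzero powers of $\cR$ are ergodic. For $\xi=(u,v)\in Y$ consider the curve
$$\gamma_\xi(y)=\big(\lambda(u-W(y)),\,y,\,v+ay\big),\qquad\text{so that}\quad\gamma_\xi(y+1)=\gamma_{\cR\xi}(y).$$
Call $\xi$ {\em regular} if this curve contains no zero of $V$. This excludes countably many values of $u$. Since $\beta(x)+W(y)$ and $z-ay$ are local first integrals of $V$, for regular $\xi$ the curve is an orbit of $V$, and the time element along it is $\lambda'(u-W(y))\,dy$. The flow $(K_t)$ therefore goes from $\gamma_\xi(0)$ to $\gamma_\xi(y)$ in time
$$\Phi(\xi,y)=\int_0^y\rho(\gamma_\xi(y'))\,\lambda'(u-W(y'))\,dy'.$$
As $dx\,dy\,dz=\lambda'(u-W(y))\,du\,dy\,dv$, the system $(K_t,\mu)$ is the special flow over $(\cR,\mathrm{Leb})$ under the integrable roof $f(\xi)=\Phi(\xi,1)$, which is bounded away from zero.

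The arc $j\le y<j+1$ of $\gamma_\xi$, $j\in\Z$, is called a {\em passage}. Passages have uniformly bounded length, because $W$ has only two critical points in $[0,1]$. Both are nondegenerate. We denote the local minimum by $y_*\in(0,1)$ and set $\tilde W=W-W(y_*)$.

\subsection{Separating sequences}
Throughout, $N=2^n$ unless stated otherwise. A {\em $q$-step function} is a function $c:\R\to\Z\cap[-q,q]$ that vanishes outside $[-N,2N]$ and has at most $q$ jumps. It has a {\em stretch} $L$ if it has no zero on some interval of length $L$. For a function $\tau$ on $\T^d$ put
$$\br{c,\tau}_\xi=\int c(y)\,\tau(\gamma_\xi(y))\,\lambda'(u-W(y))\,dy .$$

\begin{definition}\label{def:sep}
A sequence $(\tau_j)$ of real smooth functions on $\T^d$ is {\em separating} if $\sum_j\|\tau_j\|_\infty\le1/2$, $\sum_j\|\tau_j\|_{C^r}<\infty$ for all $r$, and the following conditions hold.
\begin{enumerate}
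\item[$P1$.] For every $q$ there is $\eta\in(0,1]$ such that, for all large $n$, all regular $\xi$ and all $q$-step functions $c$ with a stretch $Nn^{-1-\eta}$, some $j$ satisfies $|\br{c,\tau_j}_\xi|\ge N^{1/10}$.
\item[$P2$.] There are sets $\cE_n=-\cE_n\subset Y$ of measure $O(n^{-1/4})$ with the following property for every $q$ and all large $n$. Let $\xi_1,\dots,\xi_r$, $r\le q$, be regular points with $\xi_i-\xi_{i'}\notin\cE_n$ for $i\ne i'$. Let $c_1,\dots,c_r$ be $q$-step functions, one of which has a stretch $Nn^{-1/10}$. Then some $j$ satisfies $|\sum_i\br{c_i,\tau_j}_{\xi_i}|\ge N^{1/10}$.
\end{enumerate}
\end{definition}

Let $\omega=(\omega_j)\in\Omega$ be independent random variables with a common $C^\infty$ density supported in $[-1,1]$.

\begin{proposition}\label{prop:crit}
Let $(\tau_j)$ be separating and $\rho=1+\sum_j\omega_j\tau_j$. For almost every $\omega$ the flow $(F_t)$ satisfies the WIP. For a set of $\omega$ of positive probability, some smooth observable has positive variance.
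\end{proposition}

\begin{proposition}\label{prop:smooth}
In the smooth case there is a separating sequence for every $d\ge2$.
\end{proposition}

\begin{proposition}\label{prop:an}
In the analytic case, for every $d\ge3$, there is a separating sequence such that $1+\sum_j\omega_j\tau_j$ is analytic for all $\omega$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The three propositions give $\rho$ for which $(F_t)$ satisfies the WIP and the classical CLT. We pass to the map $K_1$. Given a smooth $A$ on $\T^d$, put $\tilde A(\bx,\theta)=\chi(\theta)A(K_{-\theta}\bx)$ for $0\le\theta<1$, where $\chi\in C_c^\infty(0,1)$ has integral one. Then, for all integers $N\ge1$,
$$\int_0^N\tilde A(F_t(\bx,0))\,dt=\sum_{j<N}A(K_j\bx).$$
Since $(\bx,\theta)=F_\theta(K_{-\theta}\bx,0)$ and $K_{-\theta}$ preserves $\mu$, the WIP for $\tilde A$ gives the WIP for $A$. Conversely, if $B$ has positive variance for $(F_t)$, then $\int_0^1B(F_t(\cdot,0))dt$ has positive variance for $K_1$.

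On a curve $\gamma_\xi$ with $\xi$ not regular, every point tends to a rest point in the past or in the future. So an ergodic invariant measure of $(K_t)$ either sits at a rest point or gives a special flow over the rotation $\cR$. Its entropy is zero by Abramov's formula. By the variational principle $K_1$ has zero topological entropy, and so does $F_1=K_1\times\mathrm{id}$.
\end{proof}

\section{Construction of a separating sequence in the smooth case}\label{sec:smooth}

\subsection{Choosing the cocycles}
Let $\varphi\in C^\infty(\T)$ satisfy $\varphi(y_*)=1$ and $\int\varphi=0$. We take its support in a small interval around $y_*$, on which $0\le\tilde W\le1/10$ and $y_*$ is the only critical point. Fix a nonzero, nonnegative $\chi\in C_c^\infty(0,1)$. For each dyadic interval $I\subset[0,1]$ let $\chi_I$ be $\chi$ rescaled to $I$, and set
$$\tau_I(x,y,z)=\eps\,e^{-(\log|I|)^2}\chi_I(x)\varphi(y).$$
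For small $\eps>0$ this countable family satisfies the summability conditions in Definition \ref{def:sep}. Let
$$\cE_n=\{(u,v):\ \|u+p\alpha\|<1/(nN)\text{ for some integer }|p|\le4N\},$$
a symmetric set of measure $O(1/n)$.

\subsection{Proof of Proposition \ref{prop:smooth}}
We prove the conclusion of $P2$ assuming only a stretch $Nn^{-2}$. The case $r=1$ is then $P1$ with $\eta=1$.

Let $P$ be the $j$-th passage of $\xi_i=(u_i,v_i)$, $-N\le j<2N$, and put $s_P=u_i+j\alpha-W(y_*)\in\T$. The points $s_P$ are $1/(nN)$-separated. Call $P$ {\em complete} if $c_i$ is constant on it, and denote the constant by $c_P$. Only $O(1)$ passages are incomplete.

On each side of $y_*$ we may use $x$ instead of $y$ as the variable of integration. This gives
\begin{equation}\label{eq:Gamma}
\sum_i\br{c_i,\chi_I\varphi}_{\xi_i}=\int\chi_I(x)\,\Gamma(\beta(x))\,dx,\qquad\Gamma(h)=\sum_P\Psi_P(s_P-h).
\end{equation}
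Here $\Psi_P$ is the $1$-periodic function defined for $0<s<1$ by
$$\Psi_P(s)=\sum_{y\in\operatorname{supp}\varphi,\ \tilde W(y)=s}\frac{c_i(j+y)\,\varphi(y)}{|W'(y)|}.$$
Always $|\Psi_P(s)|\lesssim s^{-1/2}$. If $P$ is complete, then $\Psi_P=c_P\Psi$. By the Morse lemma $\Psi(s)=s^{-1/2}\tilde\varphi(s)$, where $\tilde\varphi$ is smooth on $[0,1]$, vanishes for $s>1/10$, and $\tilde\varphi(0)>0$. Also $\int\Psi=\int\varphi=0$.

The stretch contains $\gtrsim Nn^{-2}$ consecutive complete passages with $c_P\ne0$. One of them, $P_0$, has $s_{P_0}\in[n^3/N,2n^3/N]$. Put
$$\delta=n^{-10}/N,\qquad\delta'=1/(2nN),\qquad H=[s_{P_0}-2\delta,\ s_{P_0}-\delta].$$
For $h\in H$ the term $P_0$ in $\Gamma(h)$ has constant sign and modulus $\gtrsim\delta^{-1/2}=n^5\sqrt N$.

All other passages have $\|s_P-h\|\ge\delta'$. So the other complete passages contribute $\sum_Pc_P\Psi^\circ(s_P-h)$, where $\Psi^\circ=\Psi\,1_{[\delta',1)}$. We may include $P_0$ in this sum, since its term is zero. The function $\Psi^\circ$ has variation $O(\sqrt{nN})$ and integral $O(1/\sqrt{nN})$, and $c_P$ is constant on $O(1)$ strings of consecutive passages. Hence the sum is $O(n^{3/2}\sqrt N)$. The incomplete passages contribute $O(\sqrt{nN})$. Consequently, for large $n$,
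\begin{equation}\label{eq:GH}
\Gamma\text{ has constant sign on }H,\quad\text{and}\quad|\Gamma|\ge\sqrt N\text{ on }H.
\end{equation}

It remains to see that $\lambda(H)$ is not too short; this is where flatness is used. Let $x\in\lambda(H)\subset(0,1/2)$. Then $\beta'(x)\ge\beta(x)\ge1/N$, which forces $x\gtrsim n^{-10}$. The logarithmic derivative of $\beta'$ is $O(x^{-11/10})$, so $\beta'$ changes by a bounded factor on $[x-x^2,x]$. Therefore $\beta(x)\gtrsim x^2\beta'(x)$, and $\beta'(x)\lesssim n^{23}/N$. It follows that $\lambda(H)$ has length $\gtrsim n^{-33}$ and contains a dyadic interval $I$ with $|I|\ge n^{-34}$. By \eqref{eq:Gamma} and \eqref{eq:GH},
$$\Big|\sum_i\br{c_i,\tau_I}_{\xi_i}\Big|\gtrsim e^{-(34\log n)^2}n^{-34}\sqrt N,$$
and this exceeds $N^{1/10}$ for large $n$. \hfill$\Box$

\section{The proof of the criterion}\label{sec:tech}

In this section we prove the first assertion of Proposition \ref{prop:crit}. The second is proved in Appendix \ref{app:var}. We write $\E$ for the expectation in $\omega$ and $\|\cdot\|_p$ for the norm of $L^p(\Omega\times Y)$. For fixed $\omega$ the norm of $L^p(Y)$ is denoted $|\cdot|_p$.

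\subsection{Twisted integrals}
Call a smooth complex function $B$ on $\T^d$ {\em normalized} if its variation along every passage is at most $1$. For $k\in\Z\setminus\{0\}$ and an interval $I$ put
$$Z_I^{k,B}(\omega,\xi)=\int_Ie(k\Phi(\xi,y))\,dB(\gamma_\xi(y)).$$
The conjugate of $Z^{k,B}_I$ is $Z^{-k,\bar B}_I$, and
\begin{equation}\label{eq:shift}
Z^{k,B}_{I+j}(\xi)=e(k\Phi(\xi,j))\,Z^{k,B}_I(\cR^j\xi),\qquad j\in\Z.
\end{equation}

Consider a product $\prod_iZ^{k_i,B_i}_{I_i}$ with $\sum k_i=0$, normalized $B_i$, and intervals $I_i\subset[-N,2N]$ with integer endpoints. It is the integral over $(y_i)\in\prod I_i$ of
$$e\Big(\sum_ik_i\Phi(\xi,y_i)\Big)=e\Big(\br{c,1}_\xi+\sum_j\omega_j\br{c,\tau_j}_\xi\Big),\qquad c=\sum_ik_i1_{(-\infty,y_i)},$$
against a measure of total variation at most $\prod|I_i|$ {\em that does not depend on $\omega$}. We call the functions $c$ the step functions of the product.

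The characteristic function of $\omega_j$ decays faster than any power. So if all step functions of the product have a stretch as in $P1$, then its expectation is $O(N^{-L})$ for every $L$, uniformly in $\xi$ and in the $B_i$. We then say that the product is {\em negligible}. The same conclusion holds for products over several points $\xi_i$ that satisfy the hypotheses of $P2$. If all $k_i$ equal $\pm k$, these bounds are uniform in $k$, because $c/k$ is a $q$-step function with $q$ independent of $k$.

A {\em block} of level $l$ is an interval $[j2^l,(j+1)2^l)$. Define
$$\fm_p(n)=\max\Big(1,\ \sup\ 2^{-l/2}\big\|Z^{k,B}_{[0,2^l)}\big\|_p\Big),$$
the supremum being over $0\le l\le n$, $k\ne0$ and normalized $B$. This number is at most $2^{n/2}$. By \eqref{eq:shift} it controls the integrals over all blocks of level at most $n$.

\subsection{The quadratic variation}
Fix $k$ and normalized $B,B'$. Let $Z_{l,j}$ and $Z'_{l,j}$ be the integrals $Z^{k,B}$ and $Z^{-k,B'}$ over the $j$-th block of level $l$. Set
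$$Q_l^n=2^{-n}\sum_{0\le j<2^{n-l}}\ \sum_{|j'-j|\le1}Z_{l,j}Z'_{l,j'},\qquad\Delta^n_l=Q^n_{l+1}-Q^n_l\quad(l<n).$$
Then
$$\Delta_l^n=2^{l-n}\sum_{0\le j<2^{n-l}}D_{l,j},\qquad D_{l,j}=2^{-l}\sum_{j'}Z_{l,j}Z'_{l,j'},$$
where $j'$ takes three values, all with $2\le|j'-j|\le3$. Every step function of $D_{l,j}$ equals $\pm k$ on an interval of length between $2^l$ and $4\cdot2^l$, and vanishes elsewhere.

By \eqref{eq:shift}, for $n'\ge n$ the functions $Q_l^{n'}$ and $\Delta^{n'}_l$ are the averages of $Q_l^n\circ\cR^{i2^n}$ and $\Delta_l^n\circ\cR^{i2^n}$ over $0\le i<2^{n'-n}$. Thus increasing $n$ does not increase the norms of sums of such functions. We refer to this as {\em averaging}. All constants in this subsection are independent of $k,B,B'$.

\begin{lemma}\label{lem:Delta}
Let $p\ge2$ be even and $\fm=\fm_{2p}(n)$. There is $\eta=\eta(p)\in(0,1/2]$ such that
\begin{equation}\label{eq:D1}
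\|\Delta_l^n\|_p\lesssim\fm^2\max\big(2^{(l-n)/2},\ l^{-(1+\eta)/2}\big),\qquad1\le l<n.
\end{equation}
Moreover, let $\nu(l)=l+1+\lfloor(1+\eta)\log_2l\rfloor$. For every interval $\Lambda$ of positive integers with $\nu(\max\Lambda)\le n$,
\begin{equation}\label{eq:D2}
\Big\|\sum_{l\in\Lambda}\Delta_l^n\Big\|_p\lesssim\fm^2\Big(\sum_{l\in\Lambda}l^{-1-\eta}\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $2\eta$ be the exponent given by $P1$ for $q=2p$. If $l$ is large and $l<n\le\nu(l)$, then a stretch $2^l/(2p)$ is long enough for $P1$. Bounded values of $l$ affect only the constants.

By averaging, it suffices to prove \eqref{eq:D1} for $n\le\nu(l)$. Expand $|\Delta_l^n|^p$ into products of $D_{l,j_1},\dots,D_{l,j_p}$ and their conjugates. If one index is at distance at least $8$ from all the others, then every step function has a stretch $2^l$, and the product is negligible. There remain $O(2^{(n-l)p/2})$ tuples, and $\|D_{l,j}\|_p\le3\fm^2$. Hence $\|\Delta_l^n\|_p^p\lesssim\fm^{2p}2^{(l-n)p/2}+2^{-l}$, which gives \eqref{eq:D1}.

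For \eqref{eq:D2} we may restrict $l$ to one residue class modulo $4p$ in $\Lambda$. We treat real parts; imaginary parts are treated in the same way. For $l,l'$ in this class put
$$A_l=\RE\Delta_l^{\nu(l)},\qquad T'_l=\sum_{l'<l}\RE\Delta_{l'}^{\nu(l)},\qquad T_l=T'_l+A_l .$$
By averaging, $\|T_l'\|_p\le\|T_{l-4p}\|_p$, where an empty sum is zero.

Consider a step function in the expansion of $A_l(T_l')^{p-1}$. The first factor is nonzero on an interval of length $2^l$. The other factors alter it on $p-1$ intervals of total length at most $4p\,2^{l-4p}\le2^{l-2}$. A stretch $2^l/(2p)$ survives, so $\int\E\big[A_l(T'_l)^{p-1}\big]d\xi=O(2^{-l})$. Taylor's formula and H\"older's inequality now give
$$\|T_l\|_p^p\le\|T_{l-4p}\|_p^p+C2^{-l}+C\|A_l\|_p^2\big(\|T'_l\|_p+\|A_l\|_p\big)^{p-2}.$$
Let $S=\max_l\|T_l\|_p$. Then $\|A_l\|_p\le2S$, and summing the last inequality yields
$$S^p\lesssim S^{p-2}\sum_l\|A_l\|_p^2+\sum_l2^{-l}.$$
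By \eqref{eq:D1}, $S$ is bounded by the right side of \eqref{eq:D2}. A final averaging completes the proof.
\end{proof}

We apply \eqref{eq:D2} to the levels below $n-2\log_2n$ and \eqref{eq:D1} to the others. Since $|Q^n_{l_0}|\le3\cdot2^{l_0}$, we obtain
\begin{equation}\label{eq:Qbd}
\|Q_l^n\|_p\le3\cdot2^{l_0}+C\fm_{2p}(n)^2\big(l_0^{-\eta/2}+2^{(l-n)/2}+n^{-1/4}\big),\qquad1\le l_0\le l\le n.
\end{equation}

\subsection{Moments}
Fix $k_1,\dots,k_s\ne0$ with $\sum k_i=0$, normalized $B_1,\dots,B_s$, and dyadic intervals $I_1,\dots,I_s\subset[0,1)$ of a common length $2^{-\kappa}$. Put
$$\Pi_n=N^{-s/2}\prod_{i=1}^sZ^{k_i,B_i}_{NI_i}.$$
A pairing of $\{1,\dots,s\}$ is {\em admissible} if $k_i+k_{i'}=0$ and $I_i=I_{i'}$ for each of its pairs $i<i'$. For such a pair let $Q_{ii'}$ be the function $2^{-\kappa}Q_l^{n-\kappa}\circ\cR^{N\min I_i}$ formed with $k_i,B_i,B_{i'}$.

\begin{lemma}\label{lem:wick}
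Let $l\le n-\kappa$ and $J=2^{n-l}$. Then
\begin{equation}\label{eq:wick}
\Pi_n=\sum_{\pi\text{ admissible}}\ \prod_{\{i,i'\}\in\pi}Q_{ii'}+U+\Err,\qquad\|\Err\|_p\lesssim J^{-1/2}\fm_{sp}(n)^s
\end{equation}
for all $p\ge1$. Here $U$ is $N^{-s/2}$ times a sum of at most $J^s$ products whose step functions all have a stretch $2^l$.
\end{lemma}

\begin{proof}
Split each $NI_i$ into blocks of level $l$ and expand. A term is indexed by block numbers $(j_1,\dots,j_s)$. Join $i$ and $i'$ if $|j_i-j_{i'}|\le1$, and call the connected components clusters. Let $U$ collect the terms in which $\sum k_i\ne0$ over some cluster. Consecutive clusters are separated by an empty block, and for a term of $U$ the step functions equal a nonzero constant on one of these blocks.

In the other terms every cluster has at least two elements. Compare these terms with the expansion of the sum over $\pi$ in \eqref{eq:wick}. A tuple with exactly $s/2$ clusters, none of which meets a block adjacent to an endpoint of some $NI_i$, occurs equally often in both. The number of remaining tuples is $O(J^{(s-1)/2})$, and they occur with bounded multiplicity. By H\"older's inequality each contributes at most $J^{-s/2}\fm_{sp}(n)^s$ in $L^p$.
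\end{proof}

\begin{lemma}\label{lem:mom}
For every $p$ we have $\sup_n\fm_p(n)<\infty$.
\end{lemma}

\begin{proof}
Let $p$ be even. Apply Lemma \ref{lem:wick} to $\Pi_n=N^{-p}|Z^{k,B}_{[0,N)}|^{2p}$ with $J$ fixed. For large $n$ the term $U$ is negligible by $P1$. Write $\fm=\fm_{2p}(n)$. By \eqref{eq:Qbd}, for $n$ large in terms of $l_0$ and $J$,
$$\|\Pi_n\|_1\le C2^{pl_0}+C\fm^{2p}\big(l_0^{-\eta/2}+J^{-1/2}+n^{-1/4}\big)^p+CJ^{-1/2}\fm^{2p},$$
with $C$ independent of $l_0,J,k,B$. Choose $l_0$ and $J$ large. Then $\|\Pi_n\|_1\le C'+\frac12\fm_{2p}(n)^{2p}$ for all $n$, the small values of $n$ being absorbed in $C'$. As $\fm_{2p}(n)$ is finite and nondecreasing in $n$, it follows that $\fm_{2p}(n)^{2p}\le2\max(C',1)$.
\end{proof}

\subsection{Almost sure estimates}
We now pass from averages over $\omega$ to a fixed typical $\omega$. Let $\Lambda_n$ be the set of integers $l$ with $n/2\le l\le n-\frac1{20}\log_2n$.

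\begin{lemma}\label{lem:LLN}
Fix $k,B,B'$ and an even $p$. Almost surely there is a number $\sigma=\sigma(\omega)$ such that $\max_{l\in\Lambda_n}|Q_l^n-\sigma|_p\to0$. Moreover $\E\sup_n\max_{l\in\Lambda_n}|Q_l^n|_p\lesssim1$, uniformly in $k,B,B'$.
\end{lemma}

\begin{proof}
We use the Rademacher--Menshov decomposition. For a dyadic interval of integers $\Lambda\subset[2^i,2^{i+1})$ put $\delta_\Lambda=\big|\sum_{l\in\Lambda}\Delta_l^{\nu(\max\Lambda)}\big|_p$, and let
$$\delta_i=\sum_{r=0}^i\Big(\sum_{|\Lambda|=2^r}\delta_\Lambda^p\Big)^{1/p}.$$
By \eqref{eq:D2} and Lemma \ref{lem:mom}, $\E\delta_i\lesssim(i+1)2^{-i\eta/2}$. So $\E\sum_i\delta_i<\infty$. An initial segment of $[2^i,2^{i+1})$ is a disjoint union of dyadic intervals of different lengths. Averaging therefore gives
$$\big|Q_l^n-Q_{2^{i_0}}^n\big|_p\le\sum_{i\ge i_0}\delta_i\qquad\text{for }2^{i_0}\le l\le n-2\log_2n .$$

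Let $\delta'_n$ be the sum of $|\Delta_l^n|_p$ over $n-2\log_2n-1\le l<n-\frac1{20}\log_2n$. Apply \eqref{eq:D1} with an even exponent $q\ge\max(p,80)$. This gives $\E(\delta_n')^q\lesssim n^{-q/40}$, which is summable. Hence $\delta'_n\to0$ almost surely and $\E\sup_n\delta_n'\lesssim1$. Together with $|Q^n_1|\le6$, these bounds prove the second assertion.

For fixed $l$, the ergodic theorem for $\cR^{2^l}$ shows that $Q_l^n$ converges in $L^p(Y)$ to a constant $\sigma_l$. Since $|\sigma_{2^{i+1}}-\sigma_{2^i}|\le\delta_i$, the numbers $\sigma_{2^i}$ have a limit $\sigma$. Letting $n\to\infty$ and then $i_0\to\infty$ proves the first assertion.
\end{proof}

From now on we take $l=n-\lfloor\frac1{10}\log_2n\rfloor$ in Lemma \ref{lem:wick}. Then $\frac12n^{1/10}\le J\le n^{1/10}$, and $l\in\Lambda_{n-\kappa}$ for large $n$.

\begin{lemma}\label{lem:U}
For every bounded function $h$ on $Y$ and every even $q$,
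$$\E\Big|\int hU\,d\xi\Big|^q\lesssim n^{-q/8}.$$
If all $k_i=\pm k$, the bound is uniform in $k$ and in the $B_i$.
\end{lemma}

\begin{proof}
Let $G$ be the real or the imaginary part of $hU$, and let $\bar G=\int G\,d\xi$. By \eqref{eq:Qbd}, \eqref{eq:wick} and Lemma \ref{lem:mom}, $\|G\|_q\lesssim1$. Let $\eps_n$ be the measure of $\cE_n$ and put
$$\mathcal G=\int_{Y^q}\prod_{i=1}^qG(\xi_i)\prod_{i<i'}\big(1-1_{\cE_n}(\xi_i-\xi_{i'})\big)\,d\xi_1\cdots d\xi_q .$$
By $P2$, $\E\mathcal G=O(1/N)$.

Expand the second product as a signed sum over graphs on $q$ vertices. The integral factors over connected components, and an isolated vertex gives $\bar G$. For a component with $t\ge2$ vertices choose a spanning tree. The differences along its edges range over a set of measure $\eps_n^{t-1}$. Applying H\"older's inequality in the remaining variable, we bound the component by $\eps_n^{t-1}|G|_q^t\le(\eps_n^{1/2}|G|_q)^t$. Therefore
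$$\bar G^q\le\mathcal G+C\sum_{t=2}^q|\bar G|^{q-t}\big(\eps_n^{1/2}|G|_q\big)^t .$$
Young's inequality gives $\bar G^q\le2\mathcal G+C\eps_n^{q/2}|G|_q^q$, and we take expectations.
\end{proof}

\begin{corollary}\label{cor:mom}
(a) Fix the data defining $\Pi_n$ and a bounded function $h$. Almost surely
$$\int h\,\Pi_n\,d\xi\ \longrightarrow\ \Big(\int h\,d\xi\Big)\sum_{\pi\text{ admissible}}\ \prod_{\{i,i'\}\in\pi}2^{-\kappa}\sigma_{ii'},$$
where $\sigma_{ii'}$ is the constant of Lemma \ref{lem:LLN} for $k_i,B_i,B_{i'}$.

(b) The quantity $C_\omega(k,B)=\sup_n2^{-n/2}\big|Z^{k,B}_{[0,2^n)}\big|_4$ satisfies $\E C_\omega(k,B)\lesssim1$, uniformly in $k\ne0$ and normalized $B$.
\end{corollary}

\begin{proof}
We have $\|\Err\|_q\lesssim n^{-1/20}$ for every $q$. With $q=40$, this and Lemma \ref{lem:U} give
$$\E\sum_n\Big(\int|\Err|\,d\xi+\Big|\int hU\,d\xi\Big|\Big)^{40}\lesssim1 .$$
Both assertions now follow from \eqref{eq:wick}, Lemma \ref{lem:LLN} and H\"older's inequality. For (b) take $h=1$ and $\Pi_n=N^{-2}|Z^{k,B}_{[0,N)}|^4$.
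\end{proof}

\subsection{Untwisted integrals}
The next lemma does not involve $\omega$.

\begin{lemma}\label{lem:untw}
Let $B\in C^\infty(\T^d)$ have zero Lebesgue mean. Then, in $L^2(Y)$,
$$\frac1{\sqrt N}\max_{0\le y\le N}\big|\br{1_{[0,y]},B}_\xi\big|\to0 .$$
\end{lemma}

\begin{proof}
Let $b(\xi)=\br{1_{[0,1]},B}_\xi$. Changing variables, we find that its Fourier coefficients are
$$\hat b(k,m)=\sum_{p,p'}\hat B(p,p',m)\int_0^1e(px-k\beta(x))\,dx\int_0^1e\big((p'+m\cdot a)y-kW(y)\big)\,dy .$$
By van der Corput's lemma the last integral is $O((\br{p'}+\br m)\br k^{-1/2})$.

In the first integral, for large $|k|$, discard the set $\|x\|\le C(\log|k|)^{-10}$. If $C$ is large, then $\beta'\gtrsim|k|^{-1/2}$ on the complement, and $\beta'$ is monotone on each half of it. So this integral is $O(\br p(\log\br k)^{-10})$. Hence $\hat b(0,0)=0$, and for every $L$
$$|\hat b(k,m)|\lesssim\br m^{-L}\br k^{-1/2}(\log\br k)^{-10}.$$
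In particular $b\in L^2$. The same argument shows that $b_1(\xi)=\br{1_{[0,1]},1}_\xi$ is in $L^2$.

Fix $m$ and a range $R\le\br k<2R$. The points $k\alpha+m\cdot a$ are $\gtrsim1/R$-separated, so by \eqref{eq:dio}
$$\sum_k\min\big(N^2,\|k\alpha+m\cdot a\|^{-2}\big)\lesssim\br m^{2C}(\log R)^4\,R\min(R,N),$$
the term $(k,m)=0$ being omitted. Let $S_jb$ denote the Birkhoff sums over $\cR$. Summing over $m$ and over dyadic $R$ gives $|S_Nb|_2^2\lesssim N(\log\br N)^{-15}$. By binary expansion,
$$\frac1{\sqrt N}\Big|\max_{j\le N}|S_jb|\Big|_2\le\sum_{l=0}^n\frac1{\sqrt N}\Big|\max_{j<2^{n-l}}|S_{2^l}b|\circ\cR^{j2^l}\Big|_2 .$$
The $l$-th term is $O((l+1)^{-7})$. For fixed $l$ it tends to zero, because the maximum of $N$ identically distributed $L^2$ variables is $o(\sqrt N)$ in $L^2$. So the sum tends to zero. For the same reason the last, incomplete passage contributes at most $\|B\|_\infty\max_{j\le N}b_1\circ\cR^j=o(\sqrt N)$.
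\end{proof}

\subsection{Proof of the WIP}\label{ss:wip}
Let $e_m$, $m\in\Z^d$, be the characters of $\T^d$. A multiple of $e_m$ of size comparable to $1/\br m$ is normalized. Fix $\omega$ such that Corollary \ref{cor:mom}(a) holds for all data formed from characters, with $h$ any character of $Y$, and such that
\begin{equation}\label{eq:sumC}
\sum_{k\ne0}\sum_m|k|^{-2}\br m^{-d-2}C_\omega(k,e_m)<\infty .
\end{equation}
By Corollary \ref{cor:mom}, almost every $\omega$ has these properties. On $Y\times\T$ define the processes
$$X^{k,m}(y)=e(k\theta)\,Z^{k,e_m}_{[0,y]}(\xi).$$

First give $Y\times\T$ the measure $h(\xi)\,d\xi\,d\theta$, where $h$ is a positive trigonometric polynomial of integral one. Consider mixed moments of the increments of the processes $N^{-1/2}X^{k,m}(N\,\cdot)$ over dyadic intervals of equal length. Those with $\sum k_i\ne0$ vanish after integration in $\theta$. The others converge by Corollary \ref{cor:mom}(a). The limits obey Wick's formula, and the family of processes is closed under conjugation. Hence the increments converge jointly to Gaussian variables, which are independent and identically distributed for different intervals.

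By binary expansion and \eqref{eq:shift}, an increment of $X^{k,m}$ between integers $y<y'$ has $L^4$ norm $O(C_\omega(k,e_m)\sqrt{y'-y})$. Within one passage $X^{k,m}$ varies by $O(\br m)$. Kolmogorov's criterion gives tightness in $C[0,1]$, and dyadic chaining gives
\begin{equation}\label{eq:max}
\Big\|\max_{y\le N}|X^{k,m}(y)|\Big\|_{L^4(Y\times\T)}\lesssim\big(C_\omega(k,e_m)+\br m\big)\sqrt N .
\end{equation}
So every real finite linear combination of the $X^{k,m}$, rescaled, converges to a Brownian motion.

Now let $A=\sum_{k,m}\hat A(k,m)\,e(k\theta)\,e_m(\bx)$ be real and smooth, with zero mean for $\mu\times d\theta$. Put
$$X^A=-\sum_{k\ne0}\sum_m\frac{\hat A(k,m)}{2\pi ik}\,X^{k,m}.$$
By \eqref{eq:sumC} and \eqref{eq:max}, the tails of this series are small in the supremum norm after rescaling, uniformly in $n$. Thus $N^{-1/2}X^A(N\,\cdot)$ also converges to a Brownian motion. By Brownian scaling, convergence along $N=2^n$ implies convergence along all real $N\to\infty$, on every bounded time interval. The limit does not depend on $h$. By approximation in $L^1$ the convergence holds for every probability density $h$, in particular for $h=f/\!\int f$.

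A point of $\T^d\times\T$ distributed according to $\mu\times d\theta$ can be written $F_s(\gamma_\xi(0),\theta)$, where $0\le s<f(\xi)$ and $(\xi,\theta)$ has density $f(\xi)/\!\int f$. Starting from $(\gamma_\xi(0),\theta)$ instead changes all ergodic integrals by at most $2f(\xi)\|A\|_\infty$, which does not affect the limit.

Define $y(t)$ by $\Phi(\xi,y(t))=t$, and let $A_0=\int A\,d\theta$. Integrating each mode $k\ne0$ by parts, we get
\begin{equation}\label{eq:ibp}
\int_0^tA\big(F_{t'}(\gamma_\xi(0),\theta)\big)\,dt'=\br{1_{[0,y(t)]},\,\rho A_0}_\xi+X^A(y(t))+O(1).
\end{equation}
By the ergodic theorem, $y(t)/t\to1/\!\int f$ almost everywhere. The function $\rho A_0$ has zero Lebesgue mean. So by Lemma \ref{lem:untw} the first term on the right is $o(\sqrt T)$ in probability, uniformly for $t\le T$. The second term is an asymptotically linear time change of $X^A$, so it converges to a Brownian motion after rescaling. This proves the WIP. \hfill$\Box$

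\section{Separating sequences. The analytic case}\label{sec:an}

Here $\beta'(x)=1-\cos2\pi x$ and $d\ge3$. Our functions depend only on $y$ and $z_1$, so we write $z,v,a$ for $z_1,v_1,a_1$. Let $\varphi$ be a real trigonometric polynomial with $\int\varphi=0$ that equals $1$ at $y_*$ and $0$ at the other critical point of $W$. For a small $\eps>0$, the sequence $(\tau_j)$ consists of the functions
\begin{equation}\label{eq:tauan}
\eps e^{-m}\varphi(y)\cos2\pi mz,\qquad\eps e^{-m}\varphi(y)\sin2\pi mz,\qquad m\ge0 .
\end{equation}
Clearly $\rho$ is analytic for all $\omega$. Let
$$\cE_n=\big\{(u,v):\ \|u+p\alpha\|\le n^{1/4}/N\text{ and }\|v+pa\|\le n^{-1/2}\text{ for some integer }|p|\le4N\big\},$$
a symmetric set of measure $O(n^{-1/4})$.

Only $O(n)$ of the functions \eqref{eq:tauan} are large enough to matter at time $2^n$, and they resolve distances of order $1/n$ in $z$. Condition $P1$ asks for slightly more. We gain it by placing zeros of a trigonometric polynomial at the few passages that are not resolved.

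\subsection{Preliminary estimates on the rotation}

\begin{lemma}\label{lem:count}
Let $R,D\ge1$ and $T\ge RD$. Suppose that $\|k\alpha+ma\|\ge1/T$ whenever $|k|\le R$, $|m|\le D$ and $(k,m)\ne0$. Let $(s_j,z_j)$ be an orbit of the rotation of $\T^2$ by $(\alpha,a)$.

(a) Among any $T$ consecutive points of the orbit, $O(T/RD)$ lie in a given box with sides $1/R$ and $1/D$.

(b) Let $G$ be a trigonometric polynomial with frequencies $|k|\le R$, $|m|\le D$, such that $|G(s,z)|\le(1+R\|s\|)^{-2}(1+D\|z-\bar z\|)^{-2}$ for some $\bar z$. Then, for every interval $I$ of integers,
$$\sum_{j\in I}G(s_j,z_j)=|I|\int G+O(T/RD).$$
\end{lemma}

\begin{proof}
Let $\vartheta$ be a summable sequence whose Fourier transform vanishes for $\|t\|\ge1/T$. For every $G$ with frequencies in the given range,
$$\sum_j\vartheta(j)G(s_j,z_j)=\Big(\sum_j\vartheta(j)\Big)\int G .$$
For (a), use Fej\'er kernels to choose nonnegative $\vartheta$ and $G$ that majorize the indicators of the time interval and of the box, with $\sum\vartheta\lesssim T$ and $\int G\lesssim1/(RD)$.

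For (b), take $\vartheta=1_I*\vartheta_0$, where $\vartheta_0$ has the same spectral property, $\sum\vartheta_0=1$, and $|\vartheta_0(j)|\lesssim T^{-1}(1+|j|/T)^{-3}$. Then $|1_I(j)-\vartheta(j)|\lesssim(1+\mathrm{dist}(j,\partial I)/T)^{-2}$. By (a), the sum of $|G|$ over any $T$ consecutive points is $O(T/RD)$, and (b) follows.
\end{proof}

Put $\ell=(\log n)^3$. By Lemma \ref{lem:freq} we may take
\begin{equation}\label{eq:T}
T=CRD\ell\ \text{ if }\sqrt N\le R\le N^2,\ D\le n^{3/2};\qquad T=Rn^C\ \text{ if }R\le\sqrt N,\ D\le n .
\end{equation}

\begin{corollary}\label{cor:sepn}
Let $N^{-3/2}\le\delta_1\le N^{-2/3}$ and $n^{-3/2}\le\delta_2\le n^{-1/2}$, with $n$ large. If an integer $p\ne0$ satisfies $\|p\alpha\|\le\delta_1$ and $\|pa\|\le\delta_2$, then $|p|\delta_1\delta_2\gtrsim\ell^{-3}$.
\end{corollary}

\begin{proof}
Let $J=\lceil C'\ell\rceil$ with $C'$ large. The points $jp(\alpha,a)$, $1\le j\le J$, lie in a box with sides $1/R=2J\delta_1$ and $1/D=2J\delta_2$. If $J|p|\le RD$, this contradicts Lemma \ref{lem:count}(a) and \eqref{eq:T}. Hence $|p|\delta_1\delta_2\ge1/(4J^3)$.
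\end{proof}

\subsection{Passages near the cusp}
Let $\chi\ge0$ be a smooth cutoff, equal to $1$ near $y_*$ and supported in a small interval around it. Put
$$g(s)=\int\chi(y)\,\lambda'(s-\tilde W(y))\,dy,\qquad s\in\T .$$
We have $\lambda'(s)\asymp\|s\|^{-2/3}$, and the $j$-th derivative of $\lambda'$ is $O(\|s\|^{-2/3-j})$. By the Morse lemma, $g$ is the convolution of $\lambda'$ with a function whose $j$-th derivative is $O(\|s\|^{-1/2-j})$.

The smooth Littlewood--Paley pieces of these two functions at frequency $R$ are therefore bounded by multiples of $R^{2/3}(1+R\|s\|)^{-2}$ and $R^{1/2}(1+R\|s\|)^{-2}$. Convolving them, we obtain a decomposition over $R=1,2,4,\dots$:
\begin{equation}\label{eq:LP}
g=\sum_Rg_R,\qquad\operatorname{supp}\hat g_R\subset[-R,R],\qquad|g_R(s)|\lesssim R^{1/6}(1+R\|s\|)^{-2},
\end{equation}
where $\int g_R=0$ for $R>1$. It follows that $g(s)\lesssim\|s\|^{-1/6}$. Integrating only over $|y-y_*|\lesssim\|s\|^{1/2}$ gives the reverse bound, so $g(s)\asymp\|s\|^{-1/6}$.

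Let $\xi_i$ and $c_i$ be as in $P1$ or $P2$. To the $j$-th passage $P$ of $\xi_i=(u_i,v_i)$ we attach
$$s_P=u_i+j\alpha-W(y_*),\qquad z_P=v_i+(j+y_*)a,\qquad w_P=\int_0^1c_i(j+y)\chi(y)\lambda'(s_P-\tilde W(y))\,dy .$$
Thus $|w_P|\lesssim\|s_P\|^{-1/6}$. If $P$ is complete, in the sense of Section \ref{sec:smooth}, then $w_P=c_Pg(s_P)$.

We discard the complete passages with $c_P=0$ and divide the others into {\em runs}. A run is either one incomplete passage, or a maximal string of consecutive complete passages of one orbit with the same $c_P$. There are at most $\bar q=q(2q+1)$ runs.

\begin{lemma}\label{lem:atoms}
Let $\psi(z)$ be a trigonometric polynomial of degree at most $n$ with $|\psi|\le1$. Then
$$\sum_i\br{c_i,\varphi\psi}_{\xi_i}=\sum_Pw_P\psi(z_P)-\sum_{P\text{ complete}}c_P\int g\int\psi+O(n^C).$$
\end{lemma}

\begin{proof}
The function $\varphi(y)\psi(z+a(y-y_*))-\chi(y)\psi(z)$ vanishes at both critical points of $W$. So it equals $W'(y)\varrho(y,z)$ for $0\le y\le1$, where $|\varrho|+|\partial_y\varrho|\lesssim n^2$. The contribution of $P$ to the left side is
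$$w_P\psi(z_P)+\int_0^1c_i(j+y)\,\varrho(y,z_P)\,W'(y)\,\lambda'(s_P-\tilde W(y))\,dy .$$
Along the passage $W'\lambda'\,dy=-dx$, so the last integral is $O(n^2)$. This settles the incomplete passages.

For a complete passage the integral equals $c_P\,r(s_P,z_P)$, where $r$ is continuous and is a trigonometric polynomial of degree at most $n$ in $z$. Since $\int\varphi=0$, we have $\int r=-\int g\int\psi$. The Fourier coefficients of $\lambda'$ are $O(\br k^{-1/3})$, and one integration by parts in $y$ gives $|\hat r(k,m)|\lesssim n^2\br k^{-4/3}$.

By \eqref{eq:dio} and the separation of the points $k\alpha$, the sum of $\|k\alpha+ma\|^{-1}$ over $R\le\br k<2R$, $|m|\le n$, $(k,m)\ne0$ is $O(n^CR\log^2R)$. Therefore all Birkhoff sums of $r-\int r$ are $O(n^C)$. We apply this to each run.
\end{proof}

\subsection{Proof of Proposition \ref{prop:an}}
We prove $P1$ and $P2$ together, with
$$\eta=\tfrac1{10}(50\bar q)^{-\bar q-1},\qquad D=\lfloor n/100\rfloor .$$
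Let $M$ be the largest number of passages in a run. Then $M\gtrsim Nn^{-1-\eta}$, and $M\gtrsim Nn^{-1/10}$ in the case of $P2$.

\medskip\noindent{\em Step 1. The heaviest passage and its neighbors.}
Let $P_0$ maximize $|w_P|$, and put $w=|w_{P_0}|$, $z_0=z_{P_0}$. The longest run contains a passage with $\|s_P\|\lesssim1/M$. Hence $w\gtrsim M^{1/6}$, and this in turn forces $\|s_{P_0}\|\lesssim1/M$. Define
$$h(P)=\max\big(M\|s_P\|,\ D\|z_P-z_0\|\big).$$

Each run contains at most one passage with $h(P)\le n^{1/10}$. Indeed, two such passages would give an integer $0<|p|\le M$ as in Corollary \ref{cor:sepn}, with $\delta_1=2n^{1/10}/M$ and $\delta_2=2n^{1/10}/D$. But then $|p|\delta_1\delta_2\lesssim n^{-4/5}$, which is impossible.

Let $T_i=n^{\eta(50\bar q)^i}$ for $0\le i\le\bar q+1$, so that $T_{\bar q+1}=n^{1/10}$. By the pigeonhole principle, one of the intervals $(T_i,T_{i+1}]$ contains no value of $h$. Call it $(T,T']$. Then $T\ge n^\eta$ and $T'=T^{50\bar q}$.

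A passage $P\ne P_0$ with $h(P)\le T$ will be called a {\em neighbor}. There are at most $\bar q$ neighbors. By the definition of $\cE_n$, they all lie on the same orbit as $P_0$. We claim that every neighbor satisfies
\begin{equation}\label{eq:nb}
\|z_P-z_0\|\ge n^{-1-2\eta}/T .
\end{equation}
Otherwise Corollary \ref{cor:sepn} applies with $|p|\le3N$, $\delta_1=2T/M$ and $\delta_2=n^{-1-2\eta}/T$. This is impossible, since $|p|\delta_1\delta_2\lesssim n^{-\eta}$.

\medskip\noindent{\em Step 2. Choosing the test function.}
Let $D_0=\lfloor D/(\bar q+1)\rfloor$. For a neighbor $P$ let $D_P=\min\big(D_0,\lfloor1/(2\|z_P-z_0\|)\rfloor\big)$. By \eqref{eq:nb}, $|\sin\pi D_P(z_0-z_P)|\gtrsim T^{-3}$. Put
$$\psi(z)=\left(\frac{\sin\pi D_0(z-z_0)}{D_0\sin\pi(z-z_0)}\right)^2\prod_{P\text{ ne}\text{ighbor}}\sin^2\pi D_P(z-z_P).$$
This is a trigonometric polynomial of degree at most $D$ with values in $[0,1]$. It vanishes at $z_P$ for every neighbor $P$, and for large $n$
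\begin{equation}\label{eq:psi}
\psi(z_0)\ge T^{-7\bar q},\qquad\psi(z)\lesssim(1+D\|z-z_0\|)^{-2}.
\end{equation}

\medskip\noindent{\em Step 3. The remaining passages.}
Let $R_0$ be the power of $2$ with $T'/2<M/R_0\le T'$. There are $O(T')$ passages with $\|s_P\|\le1/R_0$. Apart from $P_0$ and the neighbors, they have $h(P)>T'$, and hence $D\|z_P-z_0\|>T'$. By \eqref{eq:psi} their total contribution to $\sum w_P\psi(z_P)$ is $O(w/T')$.

The incomplete passages with $\|s_P\|>1/R_0$ contribute $O(R_0^{1/6})$. For the complete ones we use the following consequence of \eqref{eq:LP}:
$$g(s)\,1_{\{\|s\|>1/R_0\}}=\sum_{R\le R_0}g_R(s)+O\big(R_0^{1/6}(1+R_0\|s\|)^{-2}\big).$$
Multiply this by $\psi(z)$ and sum over a run $I$. Since $|I|\le M\le R_0D$, Lemma \ref{lem:count}(a) and \eqref{eq:T} bound the sum of the error terms by $O(\ell R_0^{1/6})$. By Lemma \ref{lem:count}(b), the sum of $g_R\psi$ differs from $|I|\int g_R\int\psi$ by $O(\ell R^{1/6})$ if $R\ge\sqrt N$, and by $O(n^CR^{1/6})$ otherwise. Thus
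$$\sum_{P\in I,\ \|s_P\|>1/R_0}g(s_P)\psi(z_P)=|I|\int g\int\psi+O\big(\ell R_0^{1/6}+N^{1/11}\big).$$

\medskip\noindent{\em Step 4. Conclusion.}
We have $R_0^{1/6}\lesssim w\,(T')^{-1/6}\le wT^{-8\bar q}$. So Lemma \ref{lem:atoms} and Steps 2 and 3 give, for large $n$,
$$\Big|\sum_i\br{c_i,\varphi\psi}_{\xi_i}\Big|\ge wT^{-7\bar q}-O\big(\ell\,wT^{-8\bar q}+N^{1/11}\big)\ge N^{1/7}.$$
The function $\varphi\psi$ is a linear combination of $O(n)$ of the functions \eqref{eq:tauan}, with coefficients $O(e^{n/100})$. Therefore one of these functions satisfies
$$\Big|\sum_i\br{c_i,\tau_j}_{\xi_i}\Big|\gtrsim n^{-1}e^{-n/100}N^{1/7},$$
and this exceeds $N^{1/10}$ for large $n$. \hfill$\Box$

\appendix

\section{Variance}\label{app:var}

We prove the second assertion of Proposition \ref{prop:crit}. Let $B_0\ge0$ be a nonzero smooth function supported near a point with $0<y<1$ and $\beta'(x)>0$. We take the support so small that, for every $\omega$, the visits of a passage to it occur within a time interval of length $1/10$. Put $X_j=Z^{1,B_0}_{[j,j+1)}$. Integration by parts gives
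$$X_0=-2\pi i\int_0^1e(\Phi)\,B_0\,d\Phi .$$
Hence $X_0\ne0$ whenever the passage meets $\{B_0>0\}$. So the correlations $C_j=\E\int X_j\overline{X_0}\,d\xi$ satisfy $C_0>0$. By $P1$, $|C_j|\lesssim\br j^{-2}$.

For $r\in\Z$ let $B_r=e\big(r(\beta(x)+W(y))\big)B_0$, where $0<y<1$. This is a smooth function on $\T^d$. On the $j$-th passage of $\xi=(u,v)$ it equals $e(r(u+j\alpha))B_0$. Therefore
$$\lim_{n\to\infty}\frac1N\big\|Z^{1,B_r}_{[0,N)}\big\|_2^2=\sum_{j\in\Z}e(rj\alpha)\,C_j .$$
The Ces\`aro means over $r$ of the right side converge to $C_0$. So we can fix $r$ for which it is positive.

By Corollary \ref{cor:mom}(a), $N^{-1}|Z^{1,B_r}_{[0,N)}|_2^2$ converges almost surely to some $\sigma(\omega)\ge0$. By Lemma \ref{lem:mom} this sequence is uniformly integrable in $\omega$. Thus $\E\sigma>0$, and $\sigma(\omega)>0$ with positive probability.

Take $A(\bx,\theta)=\RE\big(e(\theta)B_r(\bx)\big)$. Then $A_0=0$ and
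$$X^A(y)=-\RE\Big(\frac{e(\theta)}{2\pi i}\,Z^{1,B_r}_{[0,y]}\Big).$$
By Corollary \ref{cor:mom}(a), $N^{-1/2}X^A(N)$ is almost surely asymptotically normal with variance $\sigma(\omega)/(8\pi^2)$. By \eqref{eq:ibp}, the variance of $A$ for $(F_t)$ is $\sigma(\omega)/(8\pi^2\int f)$. It is positive with positive probability. \hfill$\Box$

\section{Choice of the frequency}\label{app:freq}

\begin{proof}[Proof of Lemma \ref{lem:freq}]
For $d=2$ there is nothing to prove. Let $d\ge3$; we first construct $a_1$. Fix a large $n_0$. For $n\ge n_0$ and $1\le m\le2^{n/5}$ put
$$\Theta=\Theta(n,m)=\begin{cases}m(\log n)^3&\text{if }m\le n^2,\\ m^3&\text{if }m>n^2.\end{cases}$$
We look for $a_1\in[0,1]$ such that, for all these $n$ and $m$,
\begin{equation}\label{eq:cantor}
\|k\alpha+ma_1\|\ge m2^{-n}\qquad\text{whenever }|k|\le2^n/(m\Theta).
\end{equation}

For given $n$ and $m$, the values of $a_1$ that violate \eqref{eq:cantor} form intervals of radius $2^{-n}$ whose centers are $\Theta2^{-n}/6$-separated. Let $r=\lfloor\log_2\Theta\rfloor\le3n/5$. A dyadic interval of generation $n-r$ meets $O(1)$ of these forbidden intervals.

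Keep all closed dyadic subintervals of $[0,1]$ of generation less than $n_0$. At generation $n\ge n_0$, keep the halves of the previously kept intervals that meet no interval forbidden at step $n$. The number $S_n$ of kept intervals satisfies
$$S_n\ge2S_{n-1}-C\sum_mS_{n-r(n,m)} .$$
We show by induction that $S_n\ge2(1-1/\log n)S_{n-1}$ for $n\ge n_0$. The inequalities for the earlier generations give
$$S_{n-r}\lesssim2^{-r}e^{4r/\log n}S_{n-1}\lesssim\Theta^{-1+6/\log n}S_{n-1}.$$
The factor $\Theta^{6/\log n}$ is bounded for $m\le n^2$, and it is at most $m$ for $m>n^2$. Hence
$$\sum_mS_{n-r(n,m)}\lesssim\Big(\sum_{m\le n^2}\frac1{m(\log n)^3}+\sum_{m>n^2}\frac1{m^2}\Big)S_{n-1}\lesssim\frac{S_{n-1}}{(\log n)^2}.$$
For $n_0$ large this closes the induction. So $S_n>0$ for all $n$, and by compactness some $a_1$ satisfies \eqref{eq:cantor}.

To obtain \eqref{eq:dio2}, apply \eqref{eq:cantor} with $2^n$ comparable to a large multiple of $Rm^2(\log\log R)^3$. To obtain \eqref{eq:dio} for $m=(m_1,0,\dots,0)$ with $m_1\ne0$, apply it with $2^n$ comparable to a large multiple of $|m_1|^6\br k\log\br k$. The case $m=0$ is a property of $\alpha$. For all other $m$, inequality \eqref{eq:dio} holds for almost every $(a_2,\dots,a_{d-2})$ by the Borel--Cantelli lemma, provided $C\ge d$.
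\end{proof}

\end{document}
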